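\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\real}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Exponential mixing and dominated splittings]{Exponential mixing for almost every volume-preserving diffeomorphism\\ with a dominated splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}

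\begin{abstract}
Let $M$ be a closed connected manifold with a smooth volume and let $2\le r<\infty$. We prove that exponential mixing is $C^r$-dense among the volume-preserving $C^r$ diffeomorphisms of $M$ that have a dominated splitting. In fact, almost every small random perturbation of such a diffeomorphism is exponentially mixing. No subbundle is assumed to be uniformly contracted or expanded. As a consequence, ergodicity is $C^r$-generic in this class for $2\le r\le\infty$.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the rate of mixing of volume-preserving diffeomorphisms about which we know only that they have a dominated splitting. Let $M$ be a closed connected $C^\infty$ manifold with a smooth probability volume $m$. A diffeomorphism $f$ has a \emph{dominated splitting} if there is a continuous $Df$-invariant decomposition $TM=E\oplus F$ into non-zero subbundles such that, for some $C,c>0$,
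\[
\|Df^n|_{E(x)}\|\cdot\|(Df^n|_{F(x)})^{-1}\|\le Ce^{-cn}\qquad\text{for all $x\in M$ and $n\ge0$.}
\]
We write $\fD^r$ for the space of $C^r$ diffeomorphisms that preserve $m$ and have a dominated splitting, with the $C^r$ topology. We call $f$ \emph{exponentially mixing} if, for each $\alpha>0$, there are $C_\alpha,c_\alpha>0$ such that
\[
\left|\int u\cdot(v\circ f^n)\,dm-\int u\,dm\int v\,dm\right|\le C_\alpha e^{-c_\alpha n}\|u\|_{C^\alpha}\|v\|_{C^\alpha}
\]
for all $n\ge0$ and $u,v\in C^\alpha(M)$. By approximation, it suffices to check this for one~$\alpha$.

\begin{Theorem}\label{th:main}
For every integer $r\ge2$, the exponentially mixing diffeomorphisms are dense in $\fD^r$. More precisely, for every $f\in\fD^r$, the random perturbation $h$ of $f$ defined in \eqref{eq:h}, which can be taken as $C^r$-close to $f$ as we wish, is exponentially mixing with probability one.
\end{Theorem}

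\begin{Corollary}\label{cor:main}
For $2\le r<\infty$, the Bernoulli diffeomorphisms are dense in $\fD^r$. For $2\le r\le\infty$, the weakly mixing diffeomorphisms, and hence the ergodic ones, form a residual subset of $\fD^r$.
\end{Corollary}

Some hypothesis is needed for such a statement, because invariant tori produce $C^r$-open sets of non-ergodic diffeomorphisms when $r$ is large \cite{CS,Xia}. Domination is the natural one, since it is necessary for ergodicity to be stable under $C^1$-small perturbations \cite{BDP,AM}. Pugh and Shub \cite{PS} conjectured that stable ergodicity is $C^r$-dense under the stronger hypothesis of partial hyperbolicity. Published results on their conjecture include the ergodicity criterion of Burns and Wilkinson \cite{BW}, the case of one-dimensional center \cite{HHU}, density in the $C^1$ topology \cite{ACW2}, and classes with pinching, bunching or averaged expansion \cite{LZ,LP,Co}. All of them use the strong stable and unstable foliations.

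A dominated splitting need not come with such foliations \cite{BV}, and stably ergodic examples without them exist \cite{Ta}. It has been conjectured that domination alone makes ergodicity typical; see \cite{DW,ACW2}. Avila, Crovisier and Wilkinson \cite{ACW1} proved that a generic element of $\fD^1$ is ergodic, using perturbations that are small only in the $C^1$ sense. For $r\ge2$, to our knowledge, it was not known even that topologically transitive maps are dense in $\fD^r$.

Rates of mixing in the presence of neutral directions go back to Dolgopyat's work on Anosov flows \cite{Do}. Tsujii \cite{Ts2} proved that exponential mixing is open and dense among volume-preserving Anosov flows in dimension three. He suggested that the reason behind it, the random nature of a generic system at small scales, should apply to much more general systems. Tsujii and Zhang then treated all smooth mixing Anosov flows in dimension three \cite{TZ1}, and the diffeomorphisms near the time-one maps of generic volume-preserving ones \cite{TZ2}. Exponential mixing up to a period is also known for partially hyperbolic maps with a two-dimensional center that expands on average \cite{COSY}. Theorem \ref{th:main} carries out Tsujii's suggestion, in its almost sure form, in every dimension and with no invariant foliation.

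In Section \ref{sec:pert}, we perturb $f$ by independent random translations in small cells of all sizes. We then reduce Theorem \ref{th:main} to two statements. Theorem \ref{th:decay} says that correlations decay exponentially modulo finitely many eigenfunctions. Theorem \ref{th:reg} implies that these eigenfunctions are continuous, and hence constant. Both rest on a simple fact: if a path passes through a cell only once, then averaging over the parameter of that cell destroys high frequencies. The difficulty is to find such cells. Without uniform expansion we have neither bounded distortion nor a Markov structure to control recurrence. Section \ref{sec:paths} replaces them by a combinatorial argument on a finite ladder of scales, and this is the main new point. Theorems \ref{th:decay} and \ref{th:reg} are proved in Sections \ref{sec:decay} and \ref{sec:reg}.

We borrow several ideas. Perturbation families with a huge number of local parameters are used in \cite{Ts1,Ts2}, and recurrence as an obstacle to independent perturbation is analyzed by Kaloshin and Hunt \cite{KH}. Our moment estimates are in the spirit of the trace method for random graphs \cite{BS}. The coding in Lemma \ref{lm:poor} is that of Ziv and Lempel \cite{ZL}, and Subsection \ref{ss:renewal} uses an operator renewal equation as in Sarig \cite{Sa}. Lemma \ref{lm:div} is a finite-time form of Anosov's absolute continuity argument. The plan of first proving that there are finitely many ergodic components and then connecting them appears, for independent random compositions, in \cite{DD,DDZ}.

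\begin{Remark}
We do not prove that the exponentially mixing diffeomorphisms contain an open set, so we do not obtain stable ergodicity. Our estimates also degenerate as $r\to\infty$. This is why, for $r=\infty$, we state only Corollary \ref{cor:main}.
\end{Remark}

\section{The random perturbation}\label{sec:pert}
Fix an integer $r\ge2$ and $f\in\fD^r$. Put $d=\dim M$ and $d_F=\dim F$. Constants that depend only on $f$ and $r$ carry the subscript $*$, and $C_*$ is a generic constant of this kind. We write $\langle u,v\rangle=\int uv\,dm$.

\subsection{Cone fields}
By \cite{Go}, there is a smooth Riemann metric for which $\|Df|_{E(x)}\|<\|(Df|_{F(x)})^{-1}\|^{-1}$ at every point. We may take $E$ and $F$ as nearly orthogonal as we like. Choose a smooth function $a:M\to\real$ such that $e^{a(x)}$ lies strictly between these two numbers.

Let $J_E^n$ and $J_F^n$ be the Jacobians of $f^n$ along $E$ and $F$. Their product is bounded above and below, because $f$ preserves $m$. Domination gives $(J^n_E)^{1/\dim E}\le Ce^{-cn}(J_F^n)^{1/d_F}$. Hence $J^n_F$ grows exponentially, uniformly on $M$.

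We can therefore choose narrow cone fields $\cC^E\supset E$ and $\cC^F\supset F$, a $C^1$-neighborhood $\cU$ of $f$, and constants $\lambda_*>0$, $\Lambda_*\ge2$, $0<\gamma_*\le\log\Lambda_*$ with $|a|\le\log\Lambda_*$, so that the following hold for all $g,g_1,\dots,g_t\in\cU$.
\begin{itemize}
\item[(D1)] $g$ and $g^{-1}$ are $\Lambda_*$-Lipschitz. The cone field $\cC^F$ is strictly invariant under $Dg$, and $\cC^E$ under $Dg^{-1}$.
\item[(D2)] $|Dg(w)|\le e^{a(x)}|w|$ for $w\in\cC^E(x)$, and $|Dg(w)|\ge e^{a(x)+\gamma_*}|w|$ for $w\in\cC^F(x)$.
\item[(D3)] On each fiber of the Grassmann bundle of $d_F$-planes in $\cC^F$, the derivative of the map induced by $Dg$ has norm at most $e^{-\gamma_*}$. The same holds for $Dg^{-1}$ and the $(d-d_F)$-planes in $\cC^E$.
\item[(D4)] $D(g_t\circ\dots\circ g_1)$ expands the volume of each $d_F$-plane in $\cC^F$ by at least $C_*^{-1}e^{\lambda_*t}$.
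\end{itemize}
Each $g\in\cU$ has a dominated splitting $E_g\oplus F_g$ inside the cones. We make the same choices for $f^{-1}$, with $E$ and $F$ exchanged.

\begin{Lemma}\label{lm:tube}
If $\cU$ and $r_*>0$ are small enough, the following holds. Let $g_1,\dots,g_t\in\cU$, $z_0,\dots,z_t\in M$ and $D>0$, and let $\mu$ be the normalized volume on a ball of radius $\rho\le r_*$. Let $Y$ be the set of points $x$ such that $\dist(g_i\circ\dots\circ g_1(x),z_i)\le r_*$ for $0\le i\le t$, and such that $D_x(g_t\circ\dots\circ g_1)$ expands the volume of each $d_F$-plane in $\cC^F$ by at least $D$. Then $\mu(Y)\le C_*\rho^{-d_F}D^{-1}$.
\end{Lemma}
\begin{proof}
Assume $Y\neq\emptyset$ and use exponential charts at the points $z_i$. On the $r_*$-ball, the derivative of $g_i$ is close to a single linear map that sends $\cC^F(z_{i-1})$ strictly into $\cC^F(z_i)$. So if the difference of two points of $Y$ lies in $\cC^F(z_0)$, the difference of their images lies in $\cC^F(z_i)$ for each $i$. Slice $Y$ by the planes parallel to $F(z_0)$. The image of a slice at time $t$ lies in a Lipschitz graph over a ball in $F(z_t)$, and hence has $d_F$-dimensional measure at most $C_*$. By the area formula, the slice has measure at most $C_*/D$. The slices that meet the ball are parametrized by a set of measure at most $C_*\rho^{d-d_F}$.
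\end{proof}

\subsection{A probability measure on the space of perturbations}
Fix finitely many charts in which $m$ is Lebesgue measure, and a compact subset of each, such that the interiors of these subsets cover $M$. Take divergence-free smooth vector fields $Y_1,\dots,Y_d$ on $\real^d$, supported in the ball of radius $2$, that equal the coordinate fields on the unit ball.

For large $k$, the \emph{cells of generation $k$} are the points $z$ of the lattice $(4d)^{-1}2^{-k}\mathbb{Z}^d$ that lie in these compact subsets. The balls of radius $2^{-k}/4$ around them cover $M$. For $w\in\real^d$ with $|w|\le1$, let $\Phi_{z,w}$ be the time-one map of the vector field
\[
y\mapsto 2^{-(r+2)k}\sum_j w_j\,Y_j\big(2^k(y-z)\big).
\]
It preserves $m$, and it is the translation by $2^{-(r+2)k}w$ on the ball of radius $2^{-k}/2$ around $z$.

Let $\omega=(w_z)$ be a family of independent random vectors, one for each cell of each generation, with a common smooth density supported in the unit ball. Divide the cells of generation $k$ into a bounded number of classes with disjoint supports, and let $\Phi^{(k)}$ be the composition of the maps $\Phi_{z,w_z}$, taken class by class. It is $C_*2^{-k}$-close to the identity in $C^{r+1}$, and it moves points by at most $C_*2^{-(r+2)k}$. Put
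\[
\Phi_\omega=\lim_{k\to\infty}\Phi^{(k_0)}\circ\Phi^{(k_0+1)}\circ\dots\circ\Phi^{(k)}.
\]
The partial products are bounded in $C^{r+1}$ and converge in $C^r$. The limit preserves $m$ and is $C_*2^{-k_0}$-close to the identity in $C^r$. With an independent copy $\omega'$ of $\omega$, we define
\begin{equation}\label{eq:h}
h=\Phi_{\omega'}^{-1}\circ f\circ\Phi_\omega.
\end{equation}
We take $k_0$ so large that $h$ lies well inside $\cU$, and likewise for $h^{-1}$. Note that $h^{-1}$ has the same form as $h$, with $f^{-1}$ in place of $f$ and with $\omega$ and $\omega'$ exchanged. Except in the proofs of Theorem \ref{th:main} and Corollary \ref{cor:main}, we fix $\omega'$ and regard only $\omega$ as random. Put $q=(r+2)(d+1)+2$.

\begin{Lemma}\label{lm:noise}
For each $x\in M$ and each sufficiently small $\delta>0$, there is a cell $z=z(x,\delta)$ with the following properties.
\begin{enumerate}
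\item If $\dist(x,y)\ge\delta$, then $h(y)$ does not depend on $w_z$.
\item Conditionally on all parameters other than $w_z$, the point $h(x)$ has a density $p$ with respect to $m$, and $\|p\|_{C^1}\le\delta^{1-q}$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Choose $k$ such that $2^{-k}$ is comparable to a small constant times $\delta$, and let $z$ be the first cell of generation $k$ within $2^{-k}/4$ of $x$. Write $h=H\circ\Phi_{z,w_z}\circ H'$, where $H$ and $H'$ do not involve $w_z$. Since finer generations act first, $H'$ moves points by at most $C_*2^{-(r+2)k}$. This gives (1), and also $h(x)=H(H'(x)+2^{-(r+2)k}w_z)$. The map $H$ preserves $m$ and its inverse is bounded in $C^1$. Hence $\|p\|_{C^1}\le C_*2^{(r+2)(d+1)k}\le\delta^{1-q}$.
\end{proof}

\subsection{Reduction to two theorems}
Let $Uv=v\circ h$, a unitary operator on $L^2(m)$. Let $\cP$ be the closed span of its eigenfunctions, and let $P$ be the orthogonal projection onto $\cP$.

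\begin{Theorem}\label{th:decay}
There is $0<s<1$ such that, almost surely, $\dim\cP<\infty$ and there are $C,c>0$ with
\begin{equation}\label{eq:decay}
|\langle u,U^n(v-Pv)\rangle|\le Ce^{-cn}\|u\|_{C^s}\|v\|_{C^s}\qquad\text{for all $n\ge0$ and $u,v\in C^s(M)$.}
\end{equation}
\end{Theorem}

For the second theorem, fix one of our charts and a real smooth function $\Psi$ supported in the unit ball of $\real^d$. For $x$ in the chosen compact subset of the chart, $e\in\real^d$ and small $\rho>0$, put
\[
\nu_{x,e,\rho}(y)=\rho^{-d}\,(\partial_e\Psi)\big((y-x)/\rho\big).
\]

\begin{Theorem}\label{th:reg}
Let $v\in C^1(M)$ be real and let $N$ be a sufficiently large integer. There is $\varepsilon>0$ such that, almost surely, for all large $k$,
\[
|\langle\nu_{x,e,\rho},\,v\circ h^{Nk}\rangle|\le\rho^\varepsilon\qquad\text{for $\rho=2^{-k}$, all $x$, and all unit vectors $e\in E_h(x)$.}
\]
\end{Theorem}

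\begin{proof}[Proof of Theorem \ref{th:main}]
Take a smooth function $\psi$ supported in the ball of radius $1/4$ with $\int\psi=1$. The function $\psi(y)-2^{-d}\psi(y/2)$ has integral zero, so it equals $\sum_j\partial_j\Psi_j$ for some smooth $\Psi_1,\dots,\Psi_d$ supported in the unit ball.

By symmetry, Theorem \ref{th:reg} also holds for $h^{-1}$ and $e\in F_h(x)$. The estimate \eqref{eq:decay} also holds for $U^{-1}$, because $P$ is symmetric and commutes with $U$. By Fubini's theorem, for almost every $(\omega,\omega')$ all these statements hold simultaneously for every chart, every $\Psi_j$, every large $N$, and every $v$ in a countable dense set of real $C^1$ functions. Fix such a parameter.

Choose $v_1,\dots,v_p$ in the dense set such that the $Pv_i$ form a basis of $\cP$. Since $\|\nu_{x,e,\rho}\|_{C^s}\le C\rho^{-d-1}$, we can fix $N$ so large that \eqref{eq:decay} and Theorem \ref{th:reg} give
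\[
|\langle\nu_{x,e,\rho},U^{Nk}Pv_i\rangle|\le2\rho^\varepsilon
\]
for some $0<\varepsilon<1$, all large $k$ and all unit vectors $e\in E_h(x)$. As $U$ is unitary on $\cP$, each $g\in\cP$ is a combination of the functions $U^{Nk}Pv_i$ with coefficients bounded independently of $k$. Hence $|\langle\nu_{x,e,\rho},g\rangle|\le C\rho^\varepsilon$. Using $h^{-1}$, we get such a bound for $e\in F_h(x)$ as well, and so for all unit vectors $e$.

Put $g_\rho(x)=\int\rho^{-d}\psi((y-x)/\rho)g(y)\,dy$. By the choice of the $\Psi_j$, we have $|g_\rho-g_{2\rho}|\le C\rho^\varepsilon$ for $\rho=2^{-k}$. Thus $g_\rho$ converges uniformly, and every $g\in\cP$ is continuous.

Now let $g$ be an eigenfunction. Its powers are also eigenfunctions, so they are linearly dependent, and $g$ takes only finitely many values. Since $M$ is connected, $g$ is constant. Therefore $Pv=\int v\,dm$, and \eqref{eq:decay} is exponential mixing.
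\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
An exponentially mixing $C^2$ diffeomorphism that preserves a smooth volume is Bernoulli \cite{DKR}. This gives the first claim.

Let $(u_j)$ be a sequence of non-zero continuous functions that is dense in the space of $L^2$ functions of mean zero. A diffeomorphism $g$ is weakly mixing if and only if, for each $j$, there is $n\ge1$ with $|\langle\bar u_j,u_j\circ g^n\rangle|<\|u_j\|_{L^2}^2/2$. For each $j$ this condition is $C^0$-open. By Theorem \ref{th:main}, it is dense in $\fD^r$ for finite $r$. If $f$ is $C^\infty$, then the maps obtained from \eqref{eq:h} by keeping finitely many generations are $C^\infty$ and converge to $h$ in $C^r$. Since $r$ is arbitrary, the condition is dense in $\fD^\infty$ too.
\end{proof}

\section{Recurrence of random paths}\label{sec:paths}

\subsection{Smoothing operators and chains}
Take finitely many smooth divergence-free vector fields $X_j$ that span every tangent space, and let $g_\xi$ be the time-one map of $\sum_j\xi_jX_j$. Let $\xi$ be a random vector with a smooth even density supported in the unit ball. For $0<\rho\le\rho_0$, where $\rho_0<1$ is so small that $g_{\rho\xi}\circ h\in\cU$, define
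\[
S_\rho u=\Exp_\xi\,[u\circ g_{\rho\xi}].
\]
The map $\xi\mapsto g_\xi(x)$ is a submersion near $0$. So $S_\rho$ has a smooth, symmetric Markov kernel $S_\rho(x,y)$ with respect to $m$. The kernel vanishes when $\dist(x,y)>C_*\rho$, it is at most $C_*\rho^{-d}$, and its gradient is at most $C_*\rho^{-d-1}$. Hence, if $\rho_0$ is small, we have for $0<s\le1$ and $\rho\le\rho'\le\rho_0$
\begin{equation}\label{eq:S}
\begin{aligned}
\|S_\rho u\|_{C^s}&\le2\|u\|_{C^s},&\quad \|(1-S_\rho)u\|_\infty&\le C_*\rho^s\|u\|_{C^s},\\
\|S_\rho u\|_{C^1}&\le C_*\rho^{-1}\|u\|_\infty,&\quad \|S_{\rho'}(1-S_\rho)u\|_\infty&\le C_*(\rho/\rho')\|u\|_\infty.
\end{aligned}
\end{equation}

For the rest of this section, fix $\kappa>0$ and positive integers $J$, $K$, $L$, and let $n$ be large. Our ladder of scales is
\[
\delta_j=\exp(-\kappa q^jn),\qquad\text{so that }\delta_{j+1}=\delta_j^{\,q},\qquad\text{and we put }\sigma=\delta_{2J+3}.
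\]
A \emph{path} is a sequence $x=(x_0,\dots,x_n)$ in $M$. Let $\mu$ be the normalized volume on a ball of radius $\rho\le r_*$, and let $\sigma_1,\dots,\sigma_n\in(0,\sigma]$. The \emph{chain} with these data is the random path with $x_0$ distributed according to $\mu$ and $x_i=g_{\sigma_i\xi_i}(h(x_{i-1}))$, where the $\xi_i$ are independent copies of $\xi$. Given $\omega$, its density with respect to $\mu\times m^n$ is
\[
\prod_{i=1}^nS_{\sigma_i}(h(x_{i-1}),x_i).
\]
We consider $K$ chains that are independent given $\omega$, possibly with different radii $\sigma_i$. Probabilities refer to the joint law of $\omega$ and the chains. The statements below hold for all sufficiently large $n$, uniformly in the ball and the radii.

If each of $x$ and $y$ is a sample path of one of the chains or an orbit of $h$, then
\begin{equation}\label{eq:shadow}
\dist(x_{t\pm i},y_{t'\pm i})\le\Lambda_*^i\big(\dist(x_t,y_{t'})+C_*\sigma\big)
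\end{equation}
whenever the indices make sense.

\begin{Definition}
Let $x$ be one of the paths, and let $Z$ be the set of points of some of the others. The following notions are relative to $Z$.
\begin{itemize}
\item A time $t$ is \emph{fresh} if $x_t$ is at distance at least $\delta_0$ from $Z\cup\{x_0,\dots,x_{t-1}\}$. It is \emph{very fresh} if $t,t+1,\dots,t+J$ are all fresh.
\item A time $\tau$ is \emph{$\delta$-isolated up to $t$} if $x_\tau$ is at distance at least $\delta$ from $Z$ and from all $x_i$ with $i\le t$, $i\ne\tau$. When $t=n$, we simply say \emph{$\delta$-isolated}.
\item A pair of times $\tau<t$ is an \emph{accident of level $j$} if $\tau$ is $\delta_j$-isolated up to $t$, and $x_t$ is at distance less than $\delta_{j+1}$ from $Z\cup\{x_0,\dots,x_\tau\}$.
\end{itemize}
\end{Definition}
These notions depend only on the paths, and not on $\omega$.

\subsection{Accidents are rare}
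\begin{Lemma}\label{lm:acc}
Conditionally on the paths that make up $Z$, the probability that $x$ has an accident of some level $j\le2J$ is at most $e^{-\kappa n/2}$.
\end{Lemma}
\begin{proof}
Fix $j$, $\tau$, $t$, and an event $\mathcal G$ defined by the paths that make up $Z$. The joint density of those paths and $(x_0,\dots,x_t)$ is the expectation over $\omega$ of a product of kernels, one for each step. Fix a configuration in which $\tau$ is $\delta_j$-isolated up to $t$, and let $z=z(x_\tau,\delta_j)$. By Lemma \ref{lm:noise}, the parameter $w_z$ occurs only in the kernel of the step from $x_\tau$ to $x_{\tau+1}$, and the average of that kernel over $w_z$ is at most $\delta_j^{1-q}$.

Replace that kernel by this constant, and forget the isolation condition. For fixed $\omega$ the kernels are doubly stochastic, so integrating over $x_{\tau+1},\dots,x_{t-1}$ gives $1$. The point $x_t$ ranges over at most $K(n+1)$ balls of radius $\delta_{j+1}$. The remaining integral is $\Prob(\mathcal G)$. So the probability that $\mathcal G$ holds and $(\tau,t)$ is an accident of level $j$ is at most
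\[
C_*Kn\,\delta_j^{1-q}\delta_{j+1}^{\,d}\,\Prob(\mathcal G)\le C_*Kn\,\delta_0\,\Prob(\mathcal G).
\]
Summing over $j$, $\tau$ and $t$ proves the lemma.
\end{proof}

\subsection{Fresh times are frequent}
Put $A_t=\sum_{i<t}a(x_i)$. For $\beta>0$, a \emph{$\beta$-horizon} is a measurable function $n'=n'(x)\in\{0,\dots,n\}$ of the path such that
\begin{equation}\label{eq:horizon}
\max\big\{e^{\lambda_*n'},\ e^{d_F(A_{n'}+\gamma_*n')}\big\}\ge\rho^{-d_F}e^{\beta n}.
\end{equation}
Fix an $(r_*/2)$-dense subset of $M$ of cardinality $N_*\ge e^{\lambda_*}$, and put $\theta(\beta)=\beta/(4\log N_*)$.

Let $\ell=\lfloor\kappa n/(2\log\Lambda_*)\rfloor$. Let $t_1$ be the first time that is not fresh and, inductively, let $t_{b+1}$ be the first time $\ge t_b+\ell$ that is not fresh. We call $[t_b,t_b+\ell)$ the \emph{repeated intervals}. Their number is at most a constant $I=I(\kappa)$, and all times outside them are fresh. The path is \emph{poor} if fewer than $\theta(\beta)n$ of the times $t\le n'$ lie outside the repeated intervals. A path that is not poor has at least $\theta(\beta)n-O(1)$ very fresh times $t\le n'-L$.

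\begin{Lemma}\label{lm:poor}
Conditionally on the paths that make up $Z$, the probability that $x$ is poor is at most $e^{-\beta n/2}$.
\end{Lemma}
\begin{proof}
Condition in addition on $\omega$ and on the jumps $\xi_i$ of $x$, so that only $x_0$ is random. Describe a poor path by the following data:
\begin{itemize}
\item the integer $n'$ and the times $t_b$;
\item for each $b$, a point $y\in Z$ or an earlier time $t'$ such that $x_{t_b}$ is within $\delta_0$ of $y$ or of $x_{t'}$;
\item for each $t\le n'$ outside the repeated intervals, a point $z_t$ of the $(r_*/2)$-dense set that is nearest to $x_t$.
\end{itemize}
The number of descriptions is at most a polynomial in $n$ times $N_*^{\theta(\beta)n}=e^{\beta n/4}$.

A description also determines points $z_t$ inside the repeated intervals: for $0\le i<\ell$, put $z_{t_b+i}=h^i(y)$ or $z_{t_b+i}=z_{t'+i}$, as the case may be. By \eqref{eq:shadow} and the choice of $\ell$, each such copying adds an error of at most $C_*\delta_0^{1/2}$. Therefore $\dist(x_t,z_t)\le r_*/2+C_*n\delta_0^{1/2}\le r_*$ for all $t\le n'$. By (D2), (D4) and \eqref{eq:horizon}, Lemma \ref{lm:tube} applies to the maps $g_{\sigma_i\xi_i}\circ h$ with $D=C_*^{-1}\rho^{-d_F}e^{\beta n}$. So each description has probability at most $C_*e^{-\beta n}$.
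\end{proof}

\begin{Remark}\label{rem:witness}
Suppose that $x$ is poor, or has an accident, relative to $Z$. Then there is a subset $Z'\subset Z$ of at most $I$ points such that the same is true relative to every set between $Z'$ and $Z$. Indeed, it suffices to keep a point of $Z$ close to each $x_{t_b}$, or to the point $x_t$ of the accident, when there is one.
\end{Remark}

\subsection{Most very fresh times are isolated}
The next lemma says that, in the absence of accidents, one very close return to a fresh point forces many returns.

\begin{Lemma}\label{lm:ladder}
Let $j\in\{0,J+1\}$ and $t_0\ge0$. Suppose that a sample path has no accident $(\tau,t)$ with $\tau\ge t_0$ at the levels $j,\dots,j+J-1$. Then all but at most $(n+1)/J$ of its very fresh times $\tau\ge t_0$ are $\delta_{j+J}$-isolated.
\end{Lemma}
\begin{proof}
Let $\tau\ge t_0$ be very fresh and not $\delta_{j+J}$-isolated. We construct times $s_0\ge s_1\ge\dots\ge s_{J-1}>\tau+J$ with
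\[
\dist(x_{\tau+i},x_{s_i})<\delta_{j+J-i}.
\]
Since $\tau$ is very fresh, a point of $Z$ or of the path that is within $\delta_0$ of $x_{\tau+i}$, other than $x_{\tau+i}$ itself, must be some $x_t$ with $t>\tau+J$. This gives $s_0$. Suppose that $s_i$ has been found. The pair $(\tau+i+1,s_i)$ is not an accident of level $j+J-i-1$, although $x_{s_i}$ is within $\delta_{j+J-i}$ of $x_{\tau+i}$. Hence $\tau+i+1$ is not $\delta_{j+J-i-1}$-isolated up to $s_i$. This gives $s_{i+1}\le s_i$.

The $J$ times $s_i-i$ are distinct. By \eqref{eq:shadow},
\[
\dist(x_\tau,x_{s_i-i})\le\Lambda_*^J(\delta_1+C_*\sigma)<\delta_0/2.
\]
The points $x_\tau$ at different fresh times are at least $\delta_0$ apart. So different $\tau$ give disjoint sets of $J$ times, and there are at most $(n+1)/J$ such $\tau$.
\end{proof}

\subsection{Cancellation at isolated times}\label{ss:cancel}
Let $\chi_i=\chi_i(x_0,\dots,x_{i-1})$, $1\le i\le n$, be continuous functions with values in $[0,1]$ that do not depend on $\omega$, and suppose that $\chi_i\equiv0$ unless $L$ divides $i$. For radii $\zeta,\sigma_i\in(0,\sigma]$, consider the signed density
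\begin{equation}\label{eq:W}
\cW(x)=\prod_{i=1}^n\Big(S_\zeta(h(x_{i-1}),x_i)-\chi_i\cdot S_{\sigma_i}(h(x_{i-1}),x_i)\Big).
\end{equation}
Observe that
\begin{equation}\label{eq:abs}
\text{$|\cW|$ is at most a sum of $2^{n/L}$ or fewer densities of chains.}
\end{equation}
The radius $\zeta$ serves only to give each step a density. No estimate will depend on it, and we will let $\zeta\to0$.

Given $K$ paths, call the $i$-th step of one of them \emph{effective} if $\chi_i=1$ and the time $i-1$ is $\delta_{2J+2}$-isolated relative to the points of all the other paths.

\begin{Lemma}\label{lm:eff}
Let $x$ be one of $K$ sample paths, and suppose that $\chi_i=1$ for all multiples $i\le n'$ of $L$. If at least $KL^2+BL$ times $\tau\le n'-L$ are $\delta_{2J+1}$-isolated relative to all the other paths, then $x$ has at least $B$ effective steps.
\end{Lemma}
\begin{proof}
For such a time $\tau$, choose $0\le i<L$ such that $L$ divides $\tau+i+1$. Suppose that $x_{\tau+i}$ is within $\delta_{2J+2}$ of another point $y_t$ of one of the $K$ paths. If $t\ge i$, then \eqref{eq:shadow} puts $x_\tau$ within $\delta_{2J+1}$ of $y_{t-i}$, which is impossible. So $t<L$. There are at most $KL$ such points $y_t$. By \eqref{eq:shadow} again, for each of them and each $i$, at most one isolated time $\tau$ can occur. Hence, with at most $KL^2$ exceptions, the step $\tau+i+1$ is effective. Each step arises from at most $L$ times $\tau$.
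\end{proof}

\begin{Lemma}\label{lm:cancel}
Let $G$ be a measurable function of $K$ paths that does not depend on $\omega$. Suppose that $|G|\le1$, and that $G$ vanishes unless the paths have at least $B$ effective steps in total. Then
\[
\left|\Exp_\omega\int G\cdot\prod_{b=1}^K\cW(x^b)\,d(\mu\times m^n)^K\right|\le2^{Kn/L}(C_*Kn\,\delta_0)^B.
\]
\end{Lemma}
\begin{proof}
Split the integral according to the positions of the first $B$ effective steps. There are at most $(Kn)^B$ cases. Fix a configuration of paths, and put $\delta=\delta_{2J+2}$. By Lemma \ref{lm:noise}, the parameter of the cell $z(x_{i-1},\delta)$ of a selected step occurs only in the factor of that step. The average of this factor over the parameter is $(S_\zeta p-S_{\sigma_i}p)(x_i)$. By \eqref{eq:S}, its absolute value is at most
\[
C_*\sigma\|p\|_{C^1}\le C_*\delta^q\delta^{1-q}\le C_*\delta_0.
\]
Replace the $B$ selected factors by this constant, and the others by their absolute values. Integrating each path from its last point to its first gives at most $2^{Kn/L}(C_*\delta_0)^B$.
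\end{proof}

\section{Proof of Theorem \ref{th:decay}}\label{sec:decay}

\subsection{Long excursions to high frequencies}
The operator $1-S_{\sigma}$ removes the frequencies well below $1/\sigma$. We show that a function is unlikely to stay at high frequencies for a long time and then come back. In this subsection, $\|\cdot\|$ denotes the operator norm on $L^\infty(m)$.

\begin{Proposition}\label{pp:op}
There is $\eta_*>0$ with the following property. For each $0<\eta\le\eta_*$ there are $c>0$ and $L_0$ such that, for $L\ge L_0$, all large multiples $n$ of $L$, and any radii $\sigma_L,\sigma_{2L},\dots,\sigma_n\le e^{-\eta n}$, the operator
\[
W=U^L(1-S_{\sigma_L})\,U^L(1-S_{\sigma_{2L}})\cdots U^L(1-S_{\sigma_n})
\]
satisfies
\[
\Prob\big(\|S_\rho^2\,W\,S_\rho\|>e^{-cn}\big)\le e^{-cn},\qquad\text{where }\rho=e^{-\eta_*n}.
\]
\end{Proposition}
\begin{proof}
We choose the constants in the following order:
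\[
\beta=\lambda_*/2,\quad\theta=\theta(\beta),\quad\beta'=\lambda_*\theta/8,\quad\theta'=\theta(\beta'),\quad\eta_*=\beta'/(16d).
\]
Then we take $J\ge8/\theta'$, put $\kappa=\eta q^{-2J-3}$ so that $\sigma=e^{-\eta n}$, and take $L_0$ with $2^{1/L_0}\le e^{\kappa/32}$. Note that $\kappa\le\beta'\le\beta$ and $\theta'\le\theta\le1$.

There is a family of at most $C_*\rho^{-d}$ balls of radius $C_*\rho\ge\rho$ such that each measure $S_\rho(y,\cdot)\,m$ is at most $C_*\mu$, where $\mu$ is the normalized volume on one of them. For these balls, the constant $n$ is a $\beta$-horizon, and $n''=\lceil\theta n/4\rceil$ is a $\beta'$-horizon.

Define $\cW$ by \eqref{eq:W}, with $\chi_i=1$ for all multiples $i$ of $L$. The corresponding operators converge to $W$ strongly on continuous functions as $\zeta\to0$. By Fatou's lemma, it is enough to prove the bound for them, uniformly in $\zeta$. With this replacement, $S_\rho WS_\rho$ has the kernel
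\[
\Theta(y,y')=\int S_\rho(y,x_0)\,\cW(x)\,S_\rho(x_n,y')\,dm^{n+1}(x).
\]
Call a path \emph{regular} if, relative to $Z=\emptyset$, it has no accident $(\tau,t)$ with $\tau>n''$ at the levels $J+1,\dots,2J$. Write $\Theta=\Theta_{\rm reg}+\Theta_{\rm irr}$ by splitting the integral according to whether $x$ is regular.

\subsubsection*{Irregular paths}
We claim that a sample path is regular if, relative to some $Z$, it is not poor for the horizon $n''$ and has no accident of level at most $2J$. Indeed, Lemma \ref{lm:ladder} with $j=0$ gives a $\delta_J$-isolated time $\tau_0\le n''$. Since there is no accident of level $J$, every $x_t$ with $t>\tau_0$ is at distance at least $\delta_{J+1}$ from $Z$. So an accident relative to $\emptyset$, with $\tau>n''$ and level at least $J+1$, would also be an accident relative to $Z$. This proves the claim.

Fix a chain, and let $\pi(\omega)$ be the probability, given $\omega$, that it is irregular. Take $K$ copies of the chain, independent given $\omega$. Apply the claim and Lemmas \ref{lm:acc} and \ref{lm:poor} to each copy in turn, with $Z$ the set of points of the preceding copies. This gives $\Exp\,\pi^K\le e^{-\kappa Kn/3}$, and hence
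\[
\Prob(\pi>e^{-\kappa n/6})\le e^{-\kappa Kn/6}.
\]
We need this for at most $C_*\rho^{-d}2^{n/L}$ chains, one for each ball and each term in \eqref{eq:abs}. Taking $K$ large, we find that, with probability at least $1-e^{-n}$,
\[
\|\Theta_{\rm irr}\|\le C_*2^{n/L}e^{-\kappa n/6}\le C_*e^{-\kappa n/8}.
\]

\subsubsection*{Regular paths}
Now let $K=2$, and write $\Theta_{\rm reg}(y,y')^2$ as an integral over two regular paths $x^1$ and $x^2$. Let $Z$ be the set of points of $x^1$, and suppose that $x^2$ is not poor relative to $Z$ for the horizon $n$. Then $x^2$ has at least $3\theta n/4-O(1)$ very fresh times in $(n'',n-L]$. Apply Lemma \ref{lm:ladder} relative to $\emptyset$, with $j=J+1$ and $t_0=n''+1$. It shows that at least $\theta n/2$ of these times are $\delta_{2J+1}$-isolated relative to $\emptyset$. Being fresh relative to $Z$, they are also $\delta_{2J+1}$-isolated relative to $Z$. By Lemma \ref{lm:eff}, $x^2$ has at least $B:=\lceil\beta/\kappa\rceil$ effective steps.

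On the set of pairs with at least $B$ effective steps we use Lemma \ref{lm:cancel}. On its complement we use \eqref{eq:abs} and Lemma \ref{lm:poor}. Since $S_\rho(x_n,y')\le C_*\rho^{-d}$, we get
\[
\Exp\,\Theta_{\rm reg}(y,y')^2\le C_*\rho^{-2d}\,2^{2n/L}\big((C_*n\delta_0)^B+e^{-\beta n/2}\big)\le C_*\rho^{-2d}\,2^{2n/L}e^{-\beta n/2}.
\]
Also $\|S_\rho\Theta_{\rm reg}\|\le C_*\rho^{-d}\iint|\Theta_{\rm reg}|\,dm\,dm$. Hence
\[
\Exp\,\|S_\rho\Theta_{\rm reg}\|\le C_*\rho^{-2d}\,2^{n/L}e^{-\beta n/4}\le C_*e^{-\beta n/16}.
\]
Markov's inequality and the bound on $\Theta_{\rm irr}$ prove the proposition with $c=\kappa/64$.
\end{proof}

\subsection{A renewal equation}\label{ss:renewal}
Put $\eta=\eta_*/32$ and $\epsilon=\min\{1/4,\ \eta_*/(8\log\Lambda_*)\}$. Let $c$ and $L_0$ be given by Proposition \ref{pp:op} with $\epsilon\eta$ in place of $\eta$. Choose $0<s\le1/4$ with $s\eta_*\le c$, and then $L\ge\max\{L_0,\ 24/(s\eta_*)\}$. Define
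\[
V=U^L,\qquad \rho_t=\rho_0e^{-\eta Lt},\qquad Q_0=1,
\]
and, for $t\ge1$,
\[
T_t=VQ_{t-1},\qquad R_t=S_{\rho_t}T_t,\qquad Q_t=(1-S_{\rho_t})T_t.
\]
Thus $R_t$ is the part of a function that first falls below the frequency $1/\rho_t$ at time $t$.

\begin{Lemma}\label{lm:renewal}
Almost surely, there is $C>0$ such that, for all $t\ge1$ and $u,v\in C^s(M)$,
\[
\|R_tv\|_{C^{2s}}\le Ce^{-t}\|v\|_{C^s}\qquad\text{and}\qquad|\langle u,Q_tv\rangle|\le Ce^{-t}\|u\|_{C^s}\|v\|_{C^s}.
\]
\end{Lemma}
\begin{proof}
We may assume that $t$ is large and $\|v\|_{C^s}\le1$. Put $n=Lt$, $t_0=\lceil\epsilon t\rceil$ and $n_1=L(t-t_0)\ge n/2$. Then
\[
T_t=W\,T_{t_0},\qquad\text{where }W=V(1-S_{\rho_{t-1}})\cdots V(1-S_{\rho_{t_0}}).
\]
All radii in $W$ are at most $e^{-\epsilon\eta n_1}$. Put $\rho=e^{-\eta_*n_1}\le e^{-\eta_*n/2}$. By Proposition \ref{pp:op} and the Borel--Cantelli lemma, almost surely $\|S_\rho^2WS_\rho\|\le e^{-cn_1}$ for all large $t$.

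On $L^\infty$, the operators $W$, $T_{t_0}$ and $T_t$ have norm at most $2^t$. By \eqref{eq:S},
\[
\|(1-S_\rho)T_{t_0}v\|_\infty\le C\rho^s\,3^t\Lambda_*^{sLt_0}\le C\,3^te^{-3s\eta_*n/8}.
\]
Writing $T_t=WS_\rho T_{t_0}+W(1-S_\rho)T_{t_0}$, we obtain
\begin{equation}\label{eq:T}
\|S_\rho^2T_tv\|_\infty\le C\,6^te^{-3s\eta_*n/8}.
\end{equation}
By \eqref{eq:S}, $\|S_{\rho_t}(1-S_\rho^2)T_tv\|_\infty\le C2^t\rho/\rho_t$. So $\|R_tv\|_\infty$ also satisfies the bound in \eqref{eq:T}. Moreover $\|R_tv\|_{C^1}\le C2^te^{\eta n}$. Interpolation gives
\[
\|R_tv\|_{C^{2s}}\le C\|R_tv\|_\infty^{1-2s}\|R_tv\|_{C^1}^{2s}\le C\,6^te^{-s\eta_*n/8}\le Ce^{-t}.
\]
Finally,
\[
\langle u,Q_tv\rangle=\langle u,S_\rho^2T_tv\rangle+\langle(1-S_\rho^2)u,T_tv\rangle-\langle u,R_tv\rangle,
\]
and the middle term is at most $C2^t\rho^s\|u\|_{C^s}$. This gives the second bound.
\end{proof}

Put $Q(z)=\sum_{t\ge0}z^tQ_t$ and $R(z)=\sum_{t\ge1}z^tR_t$. The identity $VQ_{t-1}=Q_t+R_t$ gives $(1-zV)Q(z)=1-R(z)$. So, for small $|z|$,
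\begin{equation}\label{eq:gen}
\sum_{t\ge0}z^t\langle u,V^tv\rangle=\big\langle u,\,Q(z)(1-R(z))^{-1}v\big\rangle.
\end{equation}
By Lemma \ref{lm:renewal}, $R(z)$ is a holomorphic family of compact operators on $C^s(M)$ for $|z|<e$, and $R(0)=0$. The analytic Fredholm theorem \cite{GS} says that $(1-R(z))^{-1}$ is then meromorphic on this disk, with principal parts of finite rank. By Lemma \ref{lm:renewal} again, \eqref{eq:gen} extends meromorphically to $|z|<e$ as a family of bounded bilinear forms on $C^s(M)$, with principal parts of finite rank.

Since $V$ is unitary, \eqref{eq:gen} is holomorphic on $|z|<1$ and is $O((1-|z|)^{-1})$ there. So its poles on the unit circle are simple. Let $|\lambda|=1$, and let $P_\lambda$ be the orthogonal projection onto $\ker(V-\lambda)$. By the spectral theorem, $(1-\lambda z)(1-zV)^{-1}$ converges strongly to $P_\lambda$ as $z\to\lambda^{-1}$ radially. Hence $V$ has only finitely many eigenvalues, each of finite multiplicity, and the principal part of \eqref{eq:gen} at $\lambda^{-1}$ is $(1-\lambda z)^{-1}\langle u,P_\lambda v\rangle$. The sum of these eigenspaces is finite-dimensional and $U$-invariant, and it contains all eigenfunctions of $U$. So it equals $\cP$.

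After we subtract these principal parts, \eqref{eq:gen} is holomorphic on a disk of radius greater than $1$. Cauchy's estimate gives \eqref{eq:decay} for the multiples $n$ of $L$. Applying this to $U^jv$ for $0\le j<L$ completes the proof of Theorem \ref{th:decay}.

\section{Proof of Theorem \ref{th:reg}}\label{sec:reg}
The idea is as follows. Two points of a $\rho$-ball that differ in the direction $E$ stay very close to each other until the ball has spread out in the direction $F$. Their difference is therefore still of high frequency when the paths begin to meet isolated cells. The time at which this happens depends on the path, so we will use non-constant weights $\chi_i$.

\subsection{The choice of the weights}
Let $\rho=2^{-k}$ and $n=Nk$. Put $\varepsilon_0=\gamma_*/(4\log\Lambda_*)\le1/4$, and define $\beta$ by $e^{\beta n}=\rho^{-\varepsilon_0}$. Let $\mu$ be the normalized volume on a ball of radius $C_*\rho\ge\rho$ that contains the support of $\nu_{x,e,\rho}$.

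For a path $(x_0,\dots,x_n)$, let $n'$ be the first time $t$ with $A_t\ge(1-\varepsilon_0)\log(1/\rho)$, and let $n'=n$ if there is no such time. This is a $\beta$-horizon. Indeed, in the first case $n'\ge\log(1/\rho)/(2\log\Lambda_*)$, so that
\[
A_{n'}+\gamma_*n'\ge(1+\varepsilon_0)\log(1/\rho).
\]
In the second case $e^{\lambda_*n}\ge\rho^{-d_F-\varepsilon_0}$, because $N$ is large.

Take $J\ge4/\theta(\beta)$, and define $\kappa$ by $\sigma=\delta_{2J+3}=\rho^{\varepsilon_0/4}$. Then $\kappa\le\beta/4$, and neither $\beta$ nor $\kappa$ depends on $k$. The large integer $L$ will be chosen below. Let $\vartheta:\real\to[0,1]$ be a Lipschitz function that equals $1$ on $(-\infty,\log\Lambda_*]$ and $0$ on $[\log\Lambda_*+1,\infty)$. For multiples $i$ of $L$, put
\[
\chi_i=\vartheta\Big(\max_{t\le i}A_t-(1-\varepsilon_0)\log(1/\rho)\Big),
\]
and put $\chi_i=0$ for the other $i$. Then $\chi_i=1$ for all multiples $i\le n'$ of $L$, and
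\begin{equation}\label{eq:supp}
e^{A_t}\le C_*\rho^{-(1-\varepsilon_0)}\quad\text{for all $t\le i$, on the support of $\chi_i$.}
\end{equation}
Define $\cW$ by \eqref{eq:W}, with $\sigma_i=\sigma$, and put
\[
\tilde v(x_0)=\lim_{\zeta\to0}\int\cW(x_0,\dots,x_n)\,v(x_n)\,dm(x_1)\cdots dm(x_n).
\]
The limit is uniform in $x_0$. It amounts to replacing each kernel $S_\zeta(h(x_{i-1}),\cdot)$ by the Dirac mass at $h(x_{i-1})$. We have $\|\tilde v\|_\infty\le2^{n/L}\|v\|_\infty$. We will show that $\langle\nu_{x,e,\rho},\tilde v\rangle$ is small for every $e$, and that $\langle\nu_{x,e,\rho},v\circ h^n-\tilde v\rangle$ is small for $e\in E_h(x)$.

\subsection{The probabilistic estimate}
\begin{Lemma}\label{lm:prob}
If $L$ is large, there is $\varepsilon>0$ such that, almost surely, $|\langle\nu_{x,e,\rho},\tilde v\rangle|\le\rho^\varepsilon$ for all large $k$, all $x$ and all unit vectors $e$.
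\end{Lemma}
\begin{proof}
Fix $x$ and a coordinate vector $e$, and put $Y=\langle\nu_{x,e,\rho},\tilde v\rangle$. Let $K$ be even. Before passing to the limit $\zeta\to0$, the power $Y^K$ is an integral over $K$ paths as in Lemma \ref{lm:cancel}, with $|G|\le C^K$. The configurations with at least $K/2$ effective steps contribute at most $C^K2^{Kn/L}(C_*Kn\delta_0)^{K/2}$ to its expectation.

On the remaining configurations we use \eqref{eq:abs}, so consider $K$ chains. Call one of them \emph{bad} if, relative to all the others, it is poor or has an accident of level less than $J$. By Lemmas \ref{lm:ladder} and \ref{lm:eff}, a chain that is not bad has an effective step. So we must bound the probability that at least $K/2$ chains are bad.

By Remark \ref{rem:witness}, each bad chain has a set of at most $I=I(\kappa)$ other chains that witness its badness. A directed graph whose out-degrees are at most $I$ can be properly colored with $2I+1$ colors. Hence there is a set $\mathcal I$ of at least $K/(4I+2)$ bad chains, all of whose witnesses lie outside $\mathcal I$. For a fixed set $\mathcal I$, order the chains so that those in $\mathcal I$ come last. Each chain in $\mathcal I$ is then poor, or has an accident, relative to the chains that precede it. By Lemmas \ref{lm:acc} and \ref{lm:poor}, this has conditional probability at most $e^{-\kappa n/3}$. So the probability that at least $K/2$ chains are bad is at most $2^Ke^{-\kappa'Kn}$, where $\kappa'=\kappa/(12I+6)$.

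Altogether, $\Exp\,Y^K\le C^K2^{Kn/L}e^{-\kappa'Kn}$ for large $n$. Note that $\kappa'$ does not depend on $K$ or $L$. Choose $L$ with $2^{1/L}\le e^{\kappa'/4}$. Then
\[
\Prob\big(|Y|>e^{-\kappa'n/2}\big)\le C^Ke^{-\kappa'Kn/4}.
\]
Take $K$ so large that this remains summable in $k$ after a union bound over the coordinate vectors and a $\rho^2$-dense set of $C\rho^{-2d}$ points $x$. Moving $x$ by $\rho^2$ changes $Y$ by at most $C\rho\,2^{n/L}$, and $Y$ is linear in $e$. The Borel--Cantelli lemma completes the proof.
\end{proof}

\subsection{Integration by parts along $E$}
This subsection is deterministic, and it is the only place where we use that $h$ is $C^2$. Fix a smooth subbundle $\widetilde E\subset\cC^E$ of dimension $d-d_F$, and put
\[
E_t(y)=Dh^{-t}\big(\widetilde E(h^t(y))\big),\qquad A_j(y)=\sum_{i<j}a(h^i(y)).
\]
Let $e\in E_h(x)$ be a unit vector. In the chart, we regard $F_h(x)$ as a constant field of planes. On the ball of radius $\rho$ around $x$, let $X$ be the $C^1$ vector field determined by
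\[
X(y)\in E_t(y)\qquad\text{and}\qquad X(y)-e\in F_h(x).
\]

\begin{Lemma}\label{lm:div}
There is $\varepsilon_1>0$, depending only on $f$ and $r$, such that for small $\rho$:
\begin{enumerate}
\item $|Dh^jX(y)|\le C_*e^{A_j(y)}$ for $0\le j\le t$;
\item $|\dv X(y)|\le C_*(t+1)\max_{j\le t}e^{A_j(y)}$;
\item $|X(y)-e|\le\rho^{\varepsilon_1}$ if $t\ge\log(1/\rho)/(4\log\Lambda_*)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The vectors $Dh^jX$, $0\le j\le t$, lie in $\cC^E$. So (1) follows from (D2).

For (3), let $j\le t$. By (D3), the plane $E_j(y)$ is within $C_*e^{-\gamma_*j}$ of $E_t(y)$, and $E_j(x)$ is within $C_*e^{-\gamma_*j}$ of $E_h(x)$. The field $E_j$ is $C_*^j$-Lipschitz. Taking $j$ to be a small multiple of $\log(1/\rho)$ gives (3).

For (2), let $\varpi$ be a smooth $d_F$-form of unit norm with kernel $\widetilde E$, defined near $h^t(y)$. Put $\Omega=(h^t)^*\varpi$. Let $\mathfrak f$ be the exterior product of a constant basis of $F_h(x)$, and put $\mathcal J=\Omega(\mathfrak f)$. The derivatives of $X$ take values in $F_h(x)$, so the Lie derivative of $\mathfrak f$ along $X$ is $-(\dv X)\mathfrak f$. Since $\iota_X\Omega=0$, Cartan's formula gives
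\[
X\mathcal J=d\Omega(X\wedge\mathfrak f)-(\dv X)\,\mathcal J.
\]
The planes $F_j(y)=Dh^j_y(F_h(x))$ lie in $\cC^F$, so they are uniformly transverse to $\widetilde E$. As $d\Omega=(h^t)^*d\varpi$, it follows that $|d\Omega(X\wedge\mathfrak f)|\le C_*|Dh^tX|\,|\mathcal J|$.

It remains to bound $X\log|\mathcal J|$. By the chain rule, $\log|\mathcal J|$ is a sum of at most $t+2$ functions with uniformly bounded derivatives on the Grassmann bundle of planes in $\cC^F$. They are evaluated at the points $(h^j(y),F_j(y))$, $0\le j\le t$. When $y$ moves along $X$, the velocity of the $j$-th point has base component $Dh^jX$. By (D3), the norm $b_j$ of its fiber component satisfies
\[
b_0\le C_*,\qquad b_{j+1}\le e^{-\gamma_*}b_j+C_*|Dh^jX|.
\]
Hence $|X\log|\mathcal J||\le C_*(t+1)\max_{j\le t}|Dh^jX|$. Together with (1), this proves (2).
\end{proof}

\subsection{End of the proof}
Expand the product \eqref{eq:W}, and group the terms according to the first step $i$ at which the factor $\chi_iS_\sigma$ is chosen. In the limit $\zeta\to0$, this gives
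\[
v\circ h^n-\tilde v=\sum_{L\mid i}G_i,\qquad G_i(y)=\Gamma_i\big(y,h(y),\dots,h^{i-1}(y)\big),
\]
where
\[
\Gamma_i(x_0,\dots,x_{i-1})=\chi_i\int S_\sigma(h(x_{i-1}),x_i)\,v_i(x_0,\dots,x_i)\,dm(x_i).
\]
Here $v_i$ is the integral of $v(x_n)$ against the signed kernels of the steps $i+1,\dots,n$. It is bounded by $C2^{n/L}$, and it depends on $x_0,\dots,x_{i-1}$ only through the Lipschitz weights $\chi_j$ with $j>i$. So $|\Gamma_i|\le C2^{n/L}$, and $\Gamma_i$ is Lipschitz in each variable with constant $Cn\,2^{n/L}\sigma^{-1}$.

Let $e\in E_h(x)$ be a unit vector, let $\nu=\nu_{x,e,\rho}$, and put $t=i-1$. Suppose first that $t<\log(1/\rho)/(4\log\Lambda_*)$. Then $G_i$ has Lipschitz constant at most $Cn^22^{n/L}\sigma^{-1}\rho^{-1/4}$. Since $\int\nu\,dm=0$, we get
\[
|\langle\nu,G_i\rangle|\le Cn^22^{n/L}\rho^{1/2}.
\]
For larger $t$, take the field $X$ of Lemma \ref{lm:div}, and put $\Psi_\rho(y)=\rho^{-d}\Psi((y-x)/\rho)$. Then $\nu=\rho\,\partial_e\Psi_\rho$, and integration by parts gives
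\[
\langle\nu,G_i\rangle=\rho\int\big((e-X)\cdot\nabla\Psi_\rho\big)G_i\,dy-\rho\int\Psi_\rho\,\big(XG_i+G_i\dv X\big)\,dy.
\]
The first term is at most $C2^{n/L}\rho^{\varepsilon_1}$. On the support of $G_i$, Lemma \ref{lm:div} and \eqref{eq:supp} give, almost everywhere,
\[
|XG_i|+|G_i\dv X|\le Cn^22^{n/L}\sigma^{-1}\rho^{-(1-\varepsilon_0)}.
\]
So the second term is at most $Cn^22^{n/L}\rho^{3\varepsilon_0/4}$. Summing over $i$, we find
\[
|\langle\nu,v\circ h^n-\tilde v\rangle|\le Cn^32^{n/L}\big(\rho^{1/2}+\rho^{\varepsilon_1}+\rho^{3\varepsilon_0/4}\big).
\]
Since $2^{n/L}=\rho^{-N/L}$, this is at most a positive power of $\rho$ when $L$ and $k$ are large. Together with Lemma \ref{lm:prob}, this proves Theorem \ref{th:reg}.

\end{document}
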